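\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\Build}{\textup{\textsf{Build}}}
\newcommand{\Select}{\textup{\textsf{Select}}}
\DeclareMathOperator{\polylog}{polylog}

\title{Sublogarithmic Single-Server Oblivious RAM\\ from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An oblivious RAM (ORAM) lets a client read and overwrite $N$ blocks of data kept on an untrusted server, without revealing which blocks it accesses. Its \emph{bandwidth overhead} is the communication per access, measured in blocks.

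When the server only stores and returns data, the optimal overhead is known to be $\Theta(\log N)$, even if the client can hold $N^{0.99}$ blocks. Smaller overhead has been obtained by letting the server compute on homomorphically encrypted data, or by using several servers that do not collude.

In this paper, we show that neither is needed. Assuming only one-way functions, we construct a \emph{single-server} ORAM with amortized overhead
\[
  O(\log^{2/3} N)
\]
and client storage of $O(N^\eps)$ blocks, for any constant $\eps>0$. The blocks have at least $\kappa\log^4 N$ bits, where $\kappa$ is the security parameter, and the server only computes XORs of stored strings. With polylogarithmic client storage, we obtain overhead $O(\log N/\log\log N)$. Both schemes are statistically secure when the client has a private random function. Hence the logarithmic lower bound does not extend to servers that compute, even for statistical security.
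\end{abstract}

\newpage

\section{Introduction}\label{sec:intro}

An oblivious RAM (ORAM)~\cite{GO96} is a protocol by which a client keeps $N$ blocks of $B$ bits on a server and accesses them one request at a time, such that the server learns nothing beyond the number of requests. Its \emph{overhead} is the amortized number of bits exchanged per request, divided by $B$.

The problem is well understood for a \emph{passive} server, which only stores and returns memory cells. Path ORAM~\cite{PathORAM} has overhead $O(\log N)$ when $B=\Omega(\log^2N)$, and OptORAMa~\cite{OptORAMa} achieves this from one-way functions for blocks of logarithmic size. Larsen and Nielsen~\cite{LN18}, strengthening a result of Goldreich and Ostrovsky~\cite{GO96}, proved that a client holding $M$ blocks needs overhead
\[
  \Omega\bigl(\log(N/M)\bigr).
\]
Their bound holds for every block size and every encoding of the data. It applies to computational security, and it allows the client free access to a private random function.

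An \emph{active} server may compute on what it stores, and the lower bound does not cover this case. Indeed, homomorphic encryption gives constant overhead for sufficiently large blocks~\cite{AKST14,Onion}. Simpler server computation, such as XORing blocks~\cite{Burst,Ring} or expanding a compressed upload~\cite{SSS12}, has reduced the total overhead only by constant factors. Abraham, Fletcher, Nayak, Pinkas and Ren~\cite{AFN17} observed that all schemes with overhead $o(\log N)$ relied on expensive tools such as homomorphic encryption. They avoided these tools by using two non-colluding servers, and Kushilevitz and Mour~\cite{KM19} gave further multi-server schemes. To our knowledge, $O(\log N)$ has remained the best overhead for one server, both from one-way functions and with statistical security.

Is this inherent? The analogy with private information retrieval (PIR) suggests that it might be, since statistically secure PIR with nontrivial communication requires more than one server~\cite{CGKS98}. One could therefore expect the logarithmic bound to hold for every statistically secure single-server ORAM, whatever the server computes.

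In this paper, we show that it does not, and that the overhead can be polynomially smaller than $\log N$. Throughout, $\kappa$ is a security parameter with $\log^2N\le\kappa\le N$.\footnote{The server follows the protocol and sees the entire transcript. Section~\ref{sec:main} gives the precise model.}

\begin{theorem}\label{thm:main}
For every constant $0<\eps<1$ and every $B\ge\kappa\log^4N$, there is a single-server ORAM with overhead $O(\log^{2/3}N)$ and client storage of $O(N^\eps)$ blocks. It is statistically secure if the client has a private random function. If one-way functions exist, this function can be replaced by a short key, and the scheme is then computationally secure.
\end{theorem}

The server in Theorem~\ref{thm:main} performs no cryptographic operations. It stores $O(N\log^{1/3}N)$ blocks, and its amortized work per request is that of XORing $\polylog N$ blocks. With the same client storage and a passive server, overhead $\Omega(\log N)$ is necessary.

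Our construction has two main ideas. The first is a way to read from one of $G$ tables, without revealing which, at amortized cost $O(\sqrt G)$ including all uploads. The second lets one uploaded block serve many levels of a hierarchical ORAM at once, at the price of touching more tables in each read. The first idea alone already breaks the logarithmic bound, and it needs very little client storage.

\begin{theorem}\label{thm:small}
For every $B\ge\kappa\log^4N$, there is a single-server ORAM with overhead $O(\log N/\log\log N)$ and client storage of $O(\log^{5/2}N)$ blocks. It has the same security guarantees as in Theorem~\ref{thm:main}.
\end{theorem}

This is the overhead that Abraham et al.~\cite{AFN17} obtain with two servers and polylogarithmic block size. Finally, we show that for active servers no superconstant lower bound can hold for all block sizes.

\begin{theorem}\label{thm:long}
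For every constant $0<\eps<1$ and every $B\ge2^{N^\eps}$, there is a single-server ORAM with overhead $O(1)$ and client storage of $O(N^\eps)$ blocks, which is statistically secure if the client has a private random function.
\end{theorem}

Several of our ingredients are known. We use a tree ORAM~\cite{SCSL11} of large arity~\cite{GGH13}, with nodes divided into slices as in~\cite{AFN17} and emptied depth by depth as in~\cite{Bucket}. XORing the wanted block with dummies is the technique of Burst ORAM and Ring ORAM~\cite{Burst,Ring}. Our tables are retrieval structures built from random linear systems~\cite{CKRT04,DP08}, also known as oblivious key-value stores~\cite{GPR21}. Reading a block from a parity and its other members is the principle behind batch codes~\cite{IKOS04}.

Hiding a useful linear query among random ones also appears in the secret-key PIR of Chen, Ishai, Mour and Rosen~\cite{CIMR26}. Their encoding is reused without limit, which requires a hardness assumption on linear codes. We use each secret row once and need no such assumption. Bitansky and Mazor~\cite{BM26} construct secret-key PIR from one-way functions, with communication $\widetilde O(\sqrt N)$ for one bit of an $N$-bit database. Their scheme uses garbled circuits, so its communication per bit grows with the security parameter.

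\section{Technical Overview}\label{sec:overview}

We first describe the construction informally. Write $L=\log N$. Since blocks are long, addresses and counters can be kept in an ordinary ORAM at little cost, and we count only the transfer of data. We regard each request as \emph{taking} an old item and \emph{putting} a new one, so that no item is read twice.

\subsection{Reading from One of Many Tables}

A hierarchical ORAM groups items into tables by age, and merges $R$ tables of one size into a table of the next size. Each item is rewritten $L/\log R$ times. To hide the age of its target, a read must touch all of the roughly $G=RL/\log R$ tables.

\paragraph{The XOR technique.}
The client can name the target's slot in one table and an unused dummy slot in each other table, and download only the XOR. However, each touch uses up a dummy that had to be uploaded earlier. The total cost is still $G\ge L$.

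\paragraph{Asking for junk.}
We instead divide the tables at random into $k$ groups and download one XOR per group. Only the group containing the target, which we call \emph{live}, must return something meaningful. If the other groups use up no dummies, then a read costs $k$ downloads and about $G/k$ dummies. This is $O(\sqrt G)$ for $k=\sqrt G$.

Ordinary slots do not allow this. A live query never names a slot twice, so a junk query that looks the same uses up slots too. We therefore associate each key with a secret random \emph{subset} of slots, and fill the table so that these slots XOR to the key's value. Dummy keys have value zero. A junk query is a fresh random subset. It has exactly the distribution of a live query, and uses up nothing.

With $R=k=\sqrt L$, the total cost is $O(L/\log L)$. This gives Theorem~\ref{thm:small}.

\subsection{Sharing Uploads between Levels}

Touches are now cheap, and the cost is dominated by rewriting. Consider a binary hierarchy. An item is copied to all $L$ levels, although it will be read from only one of them. We cannot skip a copy, because we do not know when the item will be requested. What we can do is to superimpose copies.

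\paragraph{Parities.}
Divide the levels into families of about $r$. Instead of rewriting one item for each level of a family, the client has the server XOR these $r$ items, and rewrites only the resulting \emph{parity}. This reduces the rewriting cost to $L/r$. To read an item, the client XORs its parity with the other $r-1$ members, which we call its \emph{companions}. Thus a read has $r$ touches per level.

Each parity can be read only once. This is why its members come from different levels. All requests in some period may concern a single level, so a parity of $r$ items from that level could be wanted $r$ times. Different levels are read on different time scales, and we will show that a take is unlikely to find its parity already used.

\paragraph{Columns.}
The server sees which tables the companions come from, and this must say nothing about the target. We place each item in a secret random \emph{column}, and form parities within columns. A column specifies a cyclic shift for every level, and the shifts of one family are independent. One shift determines the table of the target's parity, and the others determine the tables of its companions. The resulting list of tables can be sampled without knowing the target.

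\subsection{Balancing the Costs}

Over $g$ consecutive levels, independent shifts for a family require $2^{\Theta(gr)}$ columns. The client must be able to hold one block per column, so we need $gr=O(\eps L)$. We therefore rewrite all items in full once every $g\approx L/r$ levels. At these points we store $O(r)$ copies of each item, for use as a companion. The three costs per request are
\[
  \underbrace{L/r}_{\text{parities}}
  \;+\;\underbrace{r\cdot L/g}_{\text{companion copies}}
  \;+\;\underbrace{\sqrt{Lr}}_{\text{touches}},
\]
and all are $O(L^{2/3})$ when $r\approx L^{1/3}$.

Occasionally an item shares its place with another, or its parity has been used. We let such a take fail. Splitting each block over $\kappa$ independent instances with an erasure code makes the error negligible.

\section{Lossy Stores and Proof of Main Theorem}\label{sec:main}

Logarithms are in base two, $[m]=\{0,\dots,m-1\}$, and $N$ is sufficiently large. We repeatedly use the following Chernoff bound. If $X$ is a sum of independent random variables in $[0,1]$ with $\mathbb E[X]\le m$, then
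\begin{equation}\label{eq:chernoff}
  \Pr[X>2m]\le e^{-m/3}.
\end{equation}

\paragraph{The model.}
All $N$ blocks are initially zero. A request names an address, returns its block, and optionally overwrites it. The sequence of requests is fixed in advance but revealed online. The server follows the protocol, and its \emph{view} consists of all messages and the boundaries between requests. Overhead counts the bits sent in both directions, including set-up, averaged over any sequence of at least $N$ requests.

On $\ell$ requests, all answers must be correct except with probability $\ell\cdot2^{-\Omega(\kappa)}$. The ORAM is \emph{statistically secure} if the views for any two sequences of $\ell$ requests have statistical distance at most $\ell\cdot2^{-\Omega(\kappa)}$. For \emph{computational security}, $N$, $B$ and $\ell$ are polynomial in $\kappa$, the error must be negligible in $\kappa$, and the views must be computationally indistinguishable. Client storage does not include the space needed to evaluate the random or pseudorandom function.

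\paragraph{Lossy stores.}
We reduce ORAM to a simpler object, which holds $\beta$-bit strings called \emph{packets}. It runs for $n$ steps. In step $t\in[n]$, the client first \emph{takes} an item $x<t$ that has not been taken before, or takes nothing. It then \emph{puts} a packet $v_t$, which becomes the value of item $t$. The sequence of takes is called the \emph{schedule}, and is fixed in advance but revealed online. The client may use a \emph{notebook}, which is a private memory of $O(n\log n)$ words of $O(\log n)$ bits, initially zero.

\begin{definition}\label{def:store}
A \emph{store} is a protocol for this task with the following properties.
\begin{enumerate}
\item \emph{Masking.} The client sends \emph{uploads} and \emph{commands}. Each upload is XORed with its own uniform mask, obtained from the random function. Each bit sent by the server is an XOR of uploaded bits specified by the commands, and the client removes the masks from it. Masks have no other use. The remaining randomness is called the \emph{coins}.
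\item \emph{Privacy.} The commands, which include the time, name and length of each upload, are determined by the schedule and the coins. Their distribution is the same for all schedules. The notebook is accessed at times fixed in advance.
\item \emph{Loss.} A take of $x$ returns $v_x$ or $\bot$. Which of the two it returns is determined by the schedule and the coins. For every schedule, each take returns $\bot$ with probability at most $1/4$.
\end{enumerate}
The store has \emph{cost} $C\ge1$ if it exchanges at most $C\beta n$ bits and accesses the notebook at most $Cn\log n$ times. It has \emph{space} $M\ge1$ if the client holds at most $M\beta$ bits outside the notebook.
\end{definition}

Since masks are always removed on receipt, we omit them when describing a store. Our main technical result is the following.

\begin{lemma}[Store Lemma]\label{lem:store}
For every constant $0<\eps<1$, all sufficiently large $n$ and all $\beta\ge\log^4n$, there is a store with cost $O(\log^{2/3}n)$ and space $O(n^\eps)$. Its server holds $O(n\log^{1/3}n)$ packets and performs $n\polylog n$ XORs of packets.
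\end{lemma}

Section~\ref{sec:store} proves this lemma. To obtain an ORAM, we keep the notebooks in the recursive version of Path ORAM, encrypted with fresh masks from the random function.

\begin{theorem}[Path ORAM~\cite{PathORAM}]\label{thm:path}
Let $m$ be polynomial in $N$. A memory of $m$ words of $O(\log N)$ bits can be kept on a passive server for polynomially many accesses, using $O(m\log N)$ bits of set-up and server storage, $O(\log^3N)$ bits of communication per access, and $O(\kappa\log^2N)$ bits of client storage. The client exceeds this storage bound with probability $2^{-\Omega(\kappa)}$ per access. If the bound is not enforced, all answers are correct and the distribution of the transcript depends only on the number of accesses.
\end{theorem}

\begin{lemma}\label{lem:reduction}
Let $n=3N$ and $B\ge\kappa\log^4N$. There is a packet size $\beta=\Theta(B/\kappa)$, with $\beta\ge\max\{B/\kappa,\log^4n\}$, for which the following holds. A store with cost $C$ and space $M$ yields an ORAM with overhead $O(C)$ and client storage of $O(M)$ blocks, which is statistically secure given a private random function.
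\end{lemma}

\begin{proof}
Use a Reed--Solomon code to encode each block as $\kappa$ packets, any $\ceil{\kappa/2}$ of which determine it. After padding, the packets have a size $\beta$ as stated. Run $\kappa$ independent stores on a common schedule, one for each packet of the encoding. Their losses are independent. By Hoeffding's inequality, a take recovers its block except with probability $e^{-\kappa/8}$. If it fails, the client continues with the zero block.

Divide the requests into epochs of $N$. Each epoch has its own $\kappa$ stores, whose $3N$ steps are used as follows.
\begin{itemize}
\item The first $N$ steps take nothing, and put the current blocks in order of address.
\item Each of the next $N$ steps serves a request. It takes the item that currently holds the requested address, and puts the new or unchanged block.
\item The last $N$ steps take the current blocks in order of address, and put zeros. They alternate with the first $N$ steps of the next epoch, which receive these blocks.
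\end{itemize}
The schedule of each epoch is determined by the requested addresses. The notebooks of an epoch, together with the map from addresses to items, are kept in one instance of Theorem~\ref{thm:path}. This instance has $O(\kappa n\log n)$ words.

In one epoch the stores exchange at most $\kappa C\beta n=O(CBN)$ bits. Path ORAM adds $O(\kappa Cn\log n\cdot\log^3N)=O(CBN)$ bits. At most two epochs are active at a time, so the client holds $O(\kappa M\beta+\kappa\log^2N)=O(MB)$ bits.

Suppose that the storage bound of Path ORAM is not enforced. Fix the requests and condition on the coins of all stores. This determines all commands, all uploads before masking, and all notebook accesses. The masked uploads are then independent uniform strings. The Path ORAM transcripts are independent of them, and have a distribution determined by the fixed access times. The replies in each store are functions of its commands and masked uploads. Hence the conditional distribution of the view depends only on the commands. The commands of different stores are independent, and their distribution does not depend on the schedules. So the distribution of the view depends only on $\ell$.

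Finally, take a union bound over all takes and all Path ORAM accesses. Since $\kappa\ge\log^2N$, the probability that a block is lost or the storage bound is exceeded is $\ell\cdot2^{-\Omega(\kappa)}$. This proves correctness and security.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:store} and~\ref{lem:reduction} give the statistically secure scheme. All its algorithms run in polynomial time. If one-way functions exist, then so do pseudorandom functions~\cite{HILL99,GGM86}, and we use one in place of the private random function. A non-negligible error probability, or an efficient distinguisher between two views, would then distinguish this function from a random one.
\end{proof}

\section{Store Lemma}\label{sec:store}

This section proves Lemma~\ref{lem:store}. Let $\mu=\ceil{\log^2n}$. We begin with two components that will be used again later, a tree and a protocol for reading from tables.

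\subsection{The Tree}\label{sec:tree}

The tree has two integer parameters, the arity $R\ge2$ and a size $S$ with $\mu\le S<n$. Let $T_h=SR^h$, and let $H$ be the least integer with $T_H\ge n$. A \emph{round of depth $h$} is an interval of steps of the form $[jT_h,(j+1)T_h)$. A round of depth $h+1$ consists of $R$ rounds of depth $h$, which we number $0,\dots,R-1$.

The \emph{nodes} of depth $h\in[H]$ are the strings in $[R]^h$. Each item has an independent uniform \emph{label} in $[R]^{H-1}$, given by the random function. For a node $\nu$ of depth $h$ and a completed round of depth $h$, the corresponding \emph{slice} is the set of items put during that round whose labels begin with $\nu$. Items remain in their slices after they are taken.

A \emph{stack} is a pair $(\nu,E)$, where $\nu$ is a node of depth $h$ and $E$ is a round of depth $h+1$. The rounds of the stack are the $R$ rounds of depth $h$ in $E$. Its slice number $a$ is the slice of $\nu$ for its round number $a$.

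\paragraph{Building slices.}
The client keeps the items of the current round of depth $0$ in a buffer. For each slice it uploads an \emph{archive}, which lists the names and values of the items, padded to $2S$ records. When a round of depth $0$ ends, the buffer becomes a slice of the root. When a round $E$ of depth $h\in\{1,\dots,H-1\}$ ends, the client goes through the nodes $\nu$ of depth $h-1$. It downloads the $R$ archives of $(\nu,E)$, splits their items by the next symbol of the label, and builds the slices of the $R$ children of $\nu$. The server then deletes the stack $(\nu,E)$. Rounds that end together are processed in increasing order of depth.

If a slice has more than $2S$ items, the excess is discarded and the store is marked \emph{broken}. A broken store continues to run, but answers every take with $\bot$.

\paragraph{Locating an item.}
Suppose $x$ is taken in step $t$. If $x$ and $t$ lie in the same round of depth $0$, then $x$ is in the buffer. Otherwise there is a unique $h\in[H]$ such that they lie in the same round $E$ of depth $h+1$, but in different rounds of depth $h$. Let $a<u$ be the numbers of these two rounds, and let $\nu$ be the length-$h$ prefix of the label of $x$. Then $x$ belongs to slice $a$ of $(\nu,E)$, and we say that the take is \emph{served} by this stack in round $u$. The quantities $h,E,a,u$ depend only on the schedule.

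The \emph{path} of a step is the label of the item taken, or a fresh uniform string if nothing is taken. Step $t$ \emph{visits} the stack $(\nu,E)$ if $t\in E$ and its path begins with $\nu$. Thus every step visits $H$ stacks. Since no item is taken twice, the paths of all steps are independent and uniform.

\begin{claim}\label{clm:tree}
There are at most $Hn/S$ slices. Maintaining the archives has cost $O(H)$ and space $O(RS)$, and its commands are fixed in advance. With probability $1-n^{-\omega(1)}$, the store is never broken and no stack is visited more than $2S$ times in one of its rounds.
\end{claim}

\begin{proof}
Depth $h$ has $R^h\floor{n/T_h}\le n/S$ slices. Each archive occupies $O(S)$ packets, and is uploaded once and downloaded at most once. This gives the first two statements. For a node and a round of depth $h$, both the size of the slice and the number of visits are sums of at most $T_h$ independent indicators of mean $R^{-h}$. By~\eqref{eq:chernoff}, each exceeds $2S$ with probability at most $e^{-\mu/3}$. Since $T_h<n$, there are at most $2Hn/S$ such pairs, and a union bound applies.
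\end{proof}

\subsection{Tables}

A \emph{table} holds key-value pairs, whose values are packets. For integer parameters $k,q,\Lambda\ge1$, we consider two operations.
\begin{itemize}
\item \Build\ creates a table with a public \emph{capacity} $m$ from at most $m$ pairs with distinct keys.
\item \Select\ is given a public list of \emph{candidates}. A candidate is a list of at most $q$ \emph{entries}, each of which names an existing table. Several entries may name the same table. The client privately chooses either nothing, or one candidate together with a key for each of its entries. The same key is never chosen twice for the same table.
\end{itemize}
The \emph{load} of a table is the total number of entries that name it, over all candidates of all \Select\ operations.

\begin{lemma}[Selection Lemma]\label{lem:select}
Let $\Lambda\ge kq\mu$ and $\beta\ge\log^4n$. Fix a sequence of operations, including the keys and private choices but not the values. Assume that $\Lambda$, the capacities, and the numbers of tables and entries are polynomial in $n$. The operations can be implemented, with the masking property of Definition~\ref{def:store}, such that the following hold.
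\begin{enumerate}
\item \Build\ uses $O(m+\Lambda/k)$ packets of communication and of temporary storage. \Select\ downloads $k$ packets, and uses $O(\log^2n)$ bits of commands and $O(1)$ notebook accesses per entry. The server performs $O(\mu)$ XORs of packets per entry.
\item The commands do not depend on the values, and their distribution depends only on the public data.
\item If a candidate is chosen and its keys are present in their tables, then \Select\ returns the XOR of their values or $\bot$. Whether it returns $\bot$ does not depend on the values.
\item If every table has load at most $\Lambda$, then with probability $1-n^{-\omega(1)}$ no \Select\ returns $\bot$.
\end{enumerate}
\end{lemma}

We prove this lemma in Section~\ref{sec:select}, and now use it to construct the store.

\subsection{Columns and Parities}

For the rest of this section, the parameters are
\begin{gather*}
  r=\bigl\lfloor(\tfrac{\eps}{3}\log n)^{1/3}\bigr\rfloor,\qquad
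  g=r^2,\qquad R=2^g,\qquad W=R^{2r},\qquad S=W/32,\\
  k=g,\qquad q=2r,\qquad \Lambda=8grS.
\end{gather*}
Then $RW\le2^{3r^3}\le n^\eps$ and $H\le\ceil{(\log n)/g}=O(r)$. For large $n$ we also have $\mu\le S<n$ and $\Lambda\ge kq\mu$.

\paragraph{Levels and colors.}
The elements of $[g]$ are called \emph{levels}. A \emph{$j$-interval} is a set $\{2^jp,\dots,2^j(p+1)-1\}$, and $p$ is its \emph{index}. At the start, the client gives each level $j$ an independent uniform \emph{color} $\chi(j)\in[r]$ and announces $\chi$. We call $\chi$ \emph{balanced} if each color has at most $2r$ levels. By~\eqref{eq:chernoff}, this fails with probability at most $re^{-r/3}$. If it fails, the store sends nothing further, makes only idle notebook accesses, and answers every take with $\bot$.

\paragraph{Columns.}
A \emph{column} is a polynomial of degree less than $2r$ over the field with $R$ elements, so there are $W$ columns. Fix distinct field elements $\alpha_0,\dots,\alpha_{g-1}$ and a bijection between the field and $[R]$. For a column $z$, let $z_j\in[R]$ be the integer corresponding to $z(\alpha_j)$. If $z$ is uniform, then any $2r$ of the integers $z_j$ are independent and uniform.

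Each item $x$ has an independent uniform column $z(x)$, given by the random function. In a given stack, the \emph{cell} $(a,z)$ consists of the items of slice $a$ that have column $z$. Let $V(a,z)$ be the XOR of their values.

\paragraph{Parities.}
For a level $j$, a column $z$, and integers $a\ge0$ and $s\ge2^j$, define
\begin{align*}
  s_j(a,z)&=2^j\bigl(\floor{a/2^j}+1\bigr)+\bigl((a-z_j)\bmod2^j\bigr),\\
  a_j(s,z)&=2^j\bigl(\floor{s/2^j}-1\bigr)+\bigl((s+z_j)\bmod2^j\bigr).
\end{align*}
The function $s_j(\cdot,z)$ maps each $j$-interval bijectively onto the next one, and $a_j(\cdot,z)$ is its inverse. For $s\in[R]$, a color $c$ and a column $z$, define the \emph{parity}
\[
  P(s,c,z)=\bigoplus_{j:\ \chi(j)=c,\ 2^j\le s}V\bigl(a_j(s,z),z\bigr).
\]
It involves only slices with numbers less than $s$.

When the client builds slice $s$ of a stack, it creates three objects besides the archive.
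\begin{itemize}
\item The \emph{grid} of slice $s$ is the array of the $W$ packets $V(s,z)$, uploaded in a fixed order.
\item The \emph{cell table} of slice $s$ has capacity $(4r+1)W$. For each column $z$ and each $e\in[4r+1]$, it maps the key $(z,e)$ to $V(s,z)$. We call these keys the \emph{copies} of the cell $(s,z)$.
\item The \emph{parity table} of slice $s$ has capacity $rW$, and maps each key $(c,z)$ to $P(s,c,z)$. The client obtains each parity with one download, by asking the server to XOR the corresponding positions of earlier grids.
\end{itemize}
The commands concerning grids depend only on $\chi$.

\subsection{The Protocol for One Step}

Consider a take of an item $x$ that lies in slice $a$ of a stack and is served in round $u$. Write $z=z(x)$. If $u=a+1$, the take is \emph{direct}, and we will read a copy of the cell $(a,z)$.

Otherwise, let $d_j=\floor{u/2^j}-\floor{a/2^j}$. Then $d_0\ge2$ and $d_g=0$. Let $i\in[g]$ be the largest level with $d_i\ge2$, and put $d=d_i$. Since $d_i\le2d_{i+1}+1$, we have $d\in\{2,3\}$. We say that the take has \emph{level} $i$ and \emph{type} $(i,d)$. Both depend only on the schedule. With $s=s_i(a,z)$, we have $2^i\le s<u$ and
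\begin{equation}\label{eq:decode}
  V(a,z)=P\bigl(s,\chi(i),z\bigr)\oplus\bigoplus_{j\in I(i,s)}V\bigl(a_j(s,z),z\bigr),
\end{equation}
where
\[
  I(i,s)=\{j\in[g]:\ j\ne i,\ \chi(j)=\chi(i),\ 2^j\le s\}.
\]
We say that the take \emph{claims} the pair $(s,z)$ in this stack. For $j\in I(i,s)$, the cell $(a_j(s,z),z)$ is its \emph{companion at level $j$}. Companions may coincide with each other or with $(a,z)$, and~\eqref{eq:decode} holds regardless. The \emph{true candidate} of the take consists of the parity table of slice $s$, followed by the cell tables of the slices $a_j(s,z)$ for $j\in I(i,s)$, in increasing order of $j$.

\paragraph{Decoys.}
For $i\in[g]$ and $d\in\{2,3\}$ with $\floor{u/2^i}\ge d$, let $J(u,i,d)$ be the $i$-interval with index $\floor{u/2^i}-d+1$. All its elements $s$ satisfy $2^i\le s<u$. Define a distribution $\mathcal D(u,i,d)$ on candidates as follows. Choose $s$ uniformly from $J(u,i,d)$. For each $j\in I(i,s)$, independently choose $b_j$ uniformly from the $j$-interval preceding the one that contains $s$. Output the parity table of slice $s$, followed by the cell tables of the slices $b_j$, in increasing order of $j$. When $\chi$ is balanced, all these candidates have at most $q=2r$ entries.

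\paragraph{The protocol.}
Every step, with or without a take, proceeds as follows.
\begin{enumerate}
\item \emph{List the candidates.} For each visited stack, let $u$ be the number of its current round. If $u\ge1$, list the candidate consisting of the cell table of slice $u-1$ alone. This is the true candidate of a direct take. Then list one candidate for each type $(i,d)$ with $\floor{u/2^i}\ge d$, in a fixed order. If the take is served by this stack and has this type, list its true candidate. Otherwise draw the candidate from $\mathcal D(u,i,d)$ with fresh coins.
\item \emph{Check the take.} A take served by a stack is \emph{refused} if
  \begin{enumerate}
  \item[(a)] its cell contains another item; or
  \item[(b)] it claims a pair that an earlier take, refused or not, claimed in this stack; or
  \item[(c)] there are not enough unused copies to give a separate one to each cell-table entry of its true candidate.
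  \end{enumerate}
\item \emph{Select.} Run \Select\ on the list. If there is a take that is served by a stack and is not refused, choose its true candidate. Use the key $(\chi(i),z)$ for the parity table, if any, and the next unused copy of the relevant cell for each cell table. In all other cases choose nothing.
\item \emph{Answer and put.} Answer $\bot$ if the take was refused or the store is broken. Otherwise answer with the value in the buffer or the result of \Select, as appropriate. Add the new item to the buffer, and build any slices that are due.
\end{enumerate}

The notebook records the number of items and of used copies for each cell, and which pairs have been claimed. This takes $O(W)$ words per slice, hence $O(Hn)$ words in total. We pad the notebook accesses to a fixed number $O(Hgr)$ per step and $O(W)$ per slice.

Rules (b) and (c) ensure that no key is chosen twice. The keys, candidates and choices are determined by the schedule, $\chi$, the labels, the columns and the fresh coins for paths and decoys. In particular, they do not depend on the internal randomness of Lemma~\ref{lem:select}, so the lemma applies after conditioning on these variables. By~\eqref{eq:decode} and rule (a), every answer other than $\bot$ is correct.

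\subsection{Privacy}

\begin{claim}\label{clm:privacy}
Fix a schedule and a balanced $\chi$. The pairs consisting of the path and the candidate list are independent across steps. In each step the path is uniform. Given the path, the candidates of the various types in the visited stacks are independent, with distributions $\mathcal D(u,i,d)$.
\end{claim}

\begin{proof}
The path and the list of a step are functions of fresh coins and of the label and column of the item taken. They do not depend on whether the take is refused. No item is taken twice, so different steps use disjoint sets of independent variables.

It remains to show that a true candidate of type $(i,d)$ has distribution $\mathcal D(u,i,d)$, given the path. The column $z$ is uniform and independent of the path. At most $2r$ levels have color $\chi(i)$, so the corresponding integers $z_j$ are independent and uniform in $[R]$. The number $s=s_i(a,z)$ depends only on $z_i$. It is uniform in the $i$-interval with index $\floor{a/2^i}+1=\floor{u/2^i}-d+1$, which is $J(u,i,d)$. Given $z_i$, each $a_j(s,z)$ with $j\in I(i,s)$ depends only on $z_j$, and is uniform in the $j$-interval preceding that of $s$. This is the definition of $\mathcal D(u,i,d)$.
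\end{proof}

Thus the public data of all \Build\ and \Select\ operations has the same distribution for every schedule, given $\chi$. By part 2 of Lemma~\ref{lem:select}, so do their commands. All other commands are determined by $\chi$. This establishes the privacy property of Definition~\ref{def:store}.

\subsection{Bounding the Loss}

Fix a schedule and a take of an item $x$ that is served by a stack of depth $h$. The next two claims bound the probability that it is refused. Their events refer to the slices as defined in Section~\ref{sec:tree}, with no items discarded.

\begin{claim}\label{clm:ab}
The probability that rule \textup{(a)} or rule \textup{(b)} applies to the take is at most $1/8$.
\end{claim}

\begin{proof}
Say that another item $y$ \emph{matches} $x$ if it has the same column and the same label prefix of length $h$. This has probability $1/(R^hW)$, and conditioned on it the common column $z$ is uniform. Fewer than $T_h$ other items are put in the same round as $x$. So rule (a) applies with probability at most $T_h/(R^hW)=S/W$.

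Now suppose that the take has type $(i,d)$ and is served in round $u$. Let $J=J(u,i,d)$, and note that $\min J>u-3\cdot2^i$. Suppose that rule (b) applies but rule (a) does not. Then an earlier take, of a matching item $y$, claims the same pair $(s,z)$ in the same stack. That take is served in a round $u'$ with $\min J\le s<u'\le u$. The schedule therefore leaves at most $3\cdot2^iT_h$ possibilities for $y$.

Fix one of them, and let $i'$ be the level of its take. If $i'=i$, then $x$ and $y$ lie in the same slice, because $s_i(\cdot,z)$ is injective. Rule (a) would then apply. So $i'\ne i$. Conditioned on $y$ matching $x$, the number claimed by $x$ is uniform in $J$ and depends only on $z_i$. The number claimed by $y$ depends only on $z_{i'}$. The two are independent, and hence equal with probability at most $2^{-i}$.

Summing over $y$, rule (b) applies without rule (a) with probability at most
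\[
  3\cdot2^iT_h\cdot\frac{1}{R^hW}\cdot2^{-i}=\frac{3S}{W}.
\]
The total is at most $4S/W=1/8$.
\end{proof}

A cell may belong to $g$ parities, but it has only $4r+1$ copies. The random coloring is what makes this number sufficient.

\begin{claim}\label{clm:c}
The probability that the take is refused by rule \textup{(c)} alone is at most $2ge^{-r/3}$.
\end{claim}

\begin{proof}
Condition on all labels and columns. This determines which pairs are claimed by which takes, since the functions $s_j$ do not involve $\chi$. The colors remain independent and uniform.

Fix a cell $(b,z)$ of the stack. A take can have this cell as its companion at level $j$ only if it claims the pair $(s_j(b,z),z)$. Among such takes, only the first passes rule (b). Let $f(j)$ be the level of that first take, if there is one, and put
\[
  X=\bigl|\{j\in[g]:\ f(j)\text{ is defined},\ f(j)\ne j,\ \chi(f(j))=\chi(j)\}\bigr|.
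\]
In addition, at most one direct take of this cell passes rule (a). Hence all takes that pass rules (a) and (b) together ask for at most $X+1$ copies of $(b,z)$.

Write $X=X_<+X_>$, where the two terms count the levels with $f(j)<j$ and with $f(j)>j$. Reveal the colors in increasing order of level. For each $j$ with $f(j)<j$, the event $\chi(j)=\chi(f(j))$ has probability $1/r$, whatever the earlier colors are. So $X_<$ is binomial with mean at most $g/r=r$. Revealing the colors in decreasing order shows the same for $X_>$. By~\eqref{eq:chernoff}, $\Pr[X>4r]\le2e^{-r/3}$.

A direct take involves one cell. A take that claims $(s,z)$ involves only cells of the form $(a_j(s,z),z)$ with $j\in[g]$ and $2^j\le s$. In both cases we have a set of at most $g$ cells that does not depend on $\chi$. If $X\le4r$ for each of them, the take is not refused by rule (c) alone. A union bound finishes the proof.
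\end{proof}

We also need to verify the load condition of the Selection Lemma.

\begin{claim}\label{clm:load}
For every balanced $\chi$, with probability $1-n^{-\omega(1)}$ every table has load at most $\Lambda$.
\end{claim}

\begin{proof}
We use the distribution given by Claim~\ref{clm:privacy}. Fix a stack, a type $(i,d)$ and a slice number $s$. At most $2^i$ rounds $u$ have $s\in J(u,i,d)$. Each has at most $S$ visits in expectation, and the candidate of type $(i,d)$ in such a visit picks $s$ with probability $2^{-i}$. So in expectation at most $S$ candidates of this type name the parity table of slice $s$. Summing over the types, this table has expected load at most $2gS$.

Next consider the cell table of slice $b$. Fix a type $(i,d)$ and a level $j\ne i$ with $\chi(j)=\chi(i)$. A candidate of this type can have $b_j=b$ only if its number $s$ lies in the $j$-interval following that of $b$. In expectation there are at most $2^jS$ such candidates, and each has $b_j=b$ with probability $2^{-j}$. Thus each of the at most $2g(2r-1)$ triples $(i,d,j)$ contributes at most $S$. The candidates for direct takes contribute at most $S$ more. The expected load is at most $4grS$.

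A single step adds at most $4gr$ to the load of a table, and the steps are independent. Applying~\eqref{eq:chernoff} to the load divided by $4gr$, the load exceeds $8grS=\Lambda$ with probability at most $e^{-S/3}$. There are at most $2Hn/S$ tables, and $S\ge\mu$.
\end{proof}

We can now combine the claims.

\begin{proof}[Proof of Lemma~\ref{lem:store}]
Masking holds by construction, and privacy was shown above. A take returns $\bot$ only if $\chi$ is unbalanced, the store is broken, the take is refused, or \Select\ returns $\bot$. None of these events depends on the values. By Claims~\ref{clm:tree}, \ref{clm:ab}, \ref{clm:c} and~\ref{clm:load} and part 4 of Lemma~\ref{lem:select}, their union has probability at most
\[
  re^{-r/3}+\tfrac18+2ge^{-r/3}+n^{-\omega(1)}\le\tfrac14
\]
for sufficiently large $n$.

For each slice, the archive and the grid take $O(W)$ packets, and the parities take $rW$ downloads. The two tables take $O(rW+\Lambda/k)=O(rW)$ packets. Each parity is requested with $O(r\log n)=O(\beta)$ bits. There are at most $Hn/S$ slices and $W=32S$, so the slices cost $O(Hr)$ per step.

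Each \Select\ downloads $k=r^2$ packets. It has $O(Hgr)=O(\log^{4/3}n)$ entries, so its commands take $O(\log^{10/3}n)=O(\beta)$ bits. The notebook is accessed $O(\log^{4/3}n)$ times per step on average. The cost is therefore
\[
  O(Hr+r^2)=O(r^2)=O(\log^{2/3}n).
\]
The space is $O(RS+rW)=O(n^\eps)$.

The server performs $O(\mu)$ XORs per entry and $O(r)$ per parity, which is $n\polylog n$ in total. It holds at most $\min\{R^{h+1},n/S\}$ slices of depth $h$ at a time. Since $R^{H-1}<n/S$, this is $O(n/S)$ slices over all depths, or $O(rn)$ packets.
\end{proof}

\section{Selection Lemma}\label{sec:select}

It remains to prove Lemma~\ref{lem:select}.

\subsection{The Protocol}

\paragraph{Rows.}
For a table of capacity $m$, let $Z=\ceil{2\Lambda/k}$, and note that $Z\ge\mu$. The table has $\ceil{(m+Z)/\mu}$ \emph{buckets} of $3\mu$ slots, and each slot holds a packet. A \emph{row} consists of a bucket and a vector in $\F_2^{3\mu}$. Its \emph{value} is the XOR of those slots of the bucket at which the vector is $1$.

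Besides the ordinary keys, we introduce \emph{blank} keys $\ast_1,\ast_2,\dots$. For each table, the random function assigns an independent uniform row to every possible key, whether or not the key is stored.

\paragraph{Build.}
The client adds the pairs $(\ast_1,0),\dots,(\ast_Z,0)$ to the given pairs. Suppose that in each bucket, the vectors of the stored keys are linearly independent. Then Gaussian elimination gives contents for the slots such that the row of every stored key has that key's value. Otherwise the client raises a \emph{failure flag} and fills the slots with zeros. In both cases it uploads the masked slots.

\paragraph{Select.}
The client assigns each candidate to one of $k$ groups, independently and uniformly at random. If a candidate is chosen, its group is \emph{live}. If nothing is chosen, no group is live. Each entry now receives a row of its table.
\begin{itemize}
\item An entry of the chosen candidate receives the row of its chosen key.
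\item An entry of another candidate in the live group receives the row of the first unused blank key of its table. If the index of this key exceeds $Z$, the client raises the failure flag, but still uses the row.
\item Every other entry receives a fresh uniform row.
\end{itemize}
The notebook holds the number of used blank keys of each table.

The client sends the candidates, their groups and the rows, in the order of the public list. For each group, the server returns the XOR of the values of all its rows. If the failure flag has ever been raised, \Select\ returns $\bot$. Otherwise it returns the reply for the live group, if there is one.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
A table has at most $6(m+Z)$ slots. A row is described by $O(\log n+\mu)$ bits and involves at most $3\mu$ slots. This gives part 1.

For part 2, the groups are uniform and independent of the private choices. Condition on all groups. Then it is determined, for each entry, whether it receives a fresh row or the row of a key, and of which key. No key of a table is used twice. Hence all the rows sent are independent and uniform, whatever the keys and private choices are. The commands consist only of the public data, the groups and these rows. The contents of the slots do depend on the rows, but they appear only in masked uploads.

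For part 3, suppose the flag has not been raised. Then all tables were built successfully, and all blank keys used so far are stored with value zero. In the live group, the rows of the chosen candidate have the values of the chosen keys, and all other rows have value zero. The reply is therefore the required XOR. The flag depends only on the keys, rows, groups and choices.

For part 4, a bucket receives at most $\mu$ stored keys in expectation. By~\eqref{eq:chernoff}, it receives more than $2\mu$ with probability at most $e^{-\mu/3}$. A list of at most $2\mu$ uniform vectors in $\F_2^{3\mu}$ has fewer than $2^{2\mu}$ nonempty sublists, each of which sums to zero with probability $2^{-3\mu}$. So the list is linearly dependent with probability at most $2^{-\mu}$.

Finally, fix a table and condition on the groups of all chosen candidates. In a \Select\ that has a chosen candidate, each other candidate joins the live group independently with probability $1/k$. If it does, it uses one blank key for each of its at most $q$ entries that name the table. So the number of blank keys used is a sum of independent variables in $[0,q]$, with mean at most $\Lambda/k$. By~\eqref{eq:chernoff}, it exceeds $Z$ with probability at most $e^{-\Lambda/(3kq)}\le e^{-\mu/3}$. A union bound over the polynomially many buckets and tables shows that the flag is raised with probability $n^{-\omega(1)}$.
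\end{proof}

\section{Small Client Storage}\label{sec:small}

The large client storage in Theorem~\ref{thm:main} comes from the columns and the large arity. If we omit the parities, a tree of small arity suffices.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Use the tree of Section~\ref{sec:tree} and Lemma~\ref{lem:select} with
\[
  R=k=\bigl\lceil\sqrt{\log n}\,\bigr\rceil,\qquad S=\mu,\qquad q=1,\qquad\Lambda=2SR.
\]
Then $\Lambda\ge kq\mu$ and $H=O(\log n/\log\log n)$. For each slice, build one table of capacity $2S$ that maps each item $x$ of the archive to $v_x$.

In each step, run \Select\ with one candidate for each completed slice of each visited stack. The candidate consists of the table of that slice. If a take of $x$ is served by a stack, choose the table of its slice and the key $x$. Otherwise choose nothing. Answer from the buffer or from \Select, unless the store is broken.

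No key is chosen twice, because no item is taken twice. The candidate lists are determined by the paths, which are independent and uniform. So privacy follows from part 2 of Lemma~\ref{lem:select}. By Claim~\ref{clm:tree}, with probability $1-n^{-\omega(1)}$ the store is not broken and every table has load at most $2SR$. By parts 3 and 4 of the lemma, each take returns its value or $\bot$, and the latter has probability $n^{-\omega(1)}$.

Each table takes $O(S+\Lambda/k)=O(S)$ packets, so the slices cost $O(H)$ per step. Each \Select\ downloads $k$ packets and has at most $HR\le\log^{3/2}n$ entries. Its commands therefore take $O(\beta)$ bits, and we pad its notebook accesses to a fixed number $O(HR)$. We obtain a store with cost $O(H+k)=O(\log n/\log\log n)$ and space $O(RS)=O(\log^{5/2}n)$. Lemma~\ref{lem:reduction} turns it into an ORAM, and computational security follows as for Theorem~\ref{thm:main}.
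\end{proof}

\section{Constant Overhead for Long Blocks}\label{sec:long}

In the Selection Lemma, each uploaded zero is used once. When packets are very long, the same zeros can be used in many reads. We cut a packet into exponentially many pieces, and align the pieces so that unwanted packets affect only half of the reply. The construction is in the spirit of coded caching~\cite{MN14} and of interference alignment in PIR~\cite{SJ17}.

\begin{lemma}\label{lem:long}
Let $2\le R\le n$, $Q=2\mu R$ and $\beta\ge2^{Q^2}$. For sufficiently large $n$, there is a store with cost $O(\log n/\log R)$ and space $O(\mu R)$.
\end{lemma}

\begin{proof}
Use the tree of Section~\ref{sec:tree} with $S=\mu$. The archives of a stack have $Q$ positions in total, which we number by $[Q]$. The notebook records the position of each item at each depth, and the number of visits to each stack. This takes $O(H)$ accesses per step on average, which we pad to fixed times.

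Let $Y=\F_2^{[Q]\times[Q]}$, with unit vectors $\mathbf 1_{e,p}$. After padding to at most twice its length, a packet $v$ can be cut into equal pieces $v(y)$ indexed by $y\in Y$. Each stack has an independent uniform secret $\sigma\in Y$. For each archive position $p$, holding a packet $v^{(p)}$ or zero, the client also uploads the array
\[
  \widetilde v^{(p)}(b,y)=
  \begin{cases}
    v^{(p)}(y)&\text{if }b=\langle\sigma,y\rangle,\\
    0&\text{otherwise,}
  \end{cases}
  \qquad(b,y)\in\F_2\times Y.
\]
This array has at most $4\beta$ bits.

Number the visits to a stack from $0$. In visit $e<Q$, the client sends one bit $c_p$ for each position $p$ of the completed slices. It sets $c_p=\sigma_{e,p}$ if the take is served by this stack and its item is at position $p$, and $c_p=\sigma_{e,p}+1$ otherwise. The server returns the array
\[
  A(b,y)=\bigoplus_p\widetilde v^{(p)}\bigl(b+c_p,\ y+\mathbf 1_{e,p}\bigr).
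\]
Take $b=\langle\sigma,y\rangle$. Since $\langle\sigma,y+\mathbf 1_{e,p}\rangle=b+\sigma_{e,p}$, the term for $p$ vanishes unless $c_p=\sigma_{e,p}$. If the wanted item is at position $p^*$, we get
\[
  A\bigl(\langle\sigma,y\rangle,y\bigr)=v^{(p^*)}(y+\mathbf 1_{e,p^*})\qquad\text{for all }y\in Y,
\]
and the client recovers the whole packet. In visits $e\ge Q$, nothing is sent, and a take served by this stack returns $\bot$. By Claim~\ref{clm:tree}, each take returns $\bot$ with probability $n^{-\omega(1)}$.

Condition on all labels and paths. Each coordinate of each secret is used for at most one transmitted bit, so these bits are independent and uniform. Everything else in the commands is determined by the paths, whose distribution does not depend on the schedule. This proves privacy.

Each slice takes $O(S)$ packets and each visit takes $O(1)$ packets. The cost is thus $O(H)=O(\log n/\log R)$, and the space is $O(RS)$.
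\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Let $n=3N$ and $R=\ceil{n^{\eps/3}}$. For large $N$ we have $Q^2\le N^\eps-\log N$. Since $\kappa\le N$, the packet size in Lemma~\ref{lem:reduction} satisfies $\beta\ge B/N\ge2^{Q^2}$. Lemma~\ref{lem:long} gives a store with cost $O(1/\eps)$ and space $O(N^\eps)$, and Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\section{Discussions}\label{sec:discuss}

We have shown that one active server suffices for sublogarithmic overhead, with no assumption beyond one-way functions. We close with what our results leave open.

\paragraph{The optimal overhead.}
We prove no lower bound for active servers. The exponent $2/3$ balances the three costs of our construction, and we do not know whether it is optimal. By Theorem~\ref{thm:long}, any superconstant lower bound for clients holding $N^\eps$ blocks must use an upper bound on the block size. For polylogarithmic client storage, we do not know whether $O(\log N/\log\log N)$ can be improved.

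\paragraph{Short blocks and constants.}
We need $B\ge\kappa\log^4N$ to pay for the rows, the notebooks and the splitting of blocks into packets. Our method gives no improvement for $B=\Theta(\log N)$. Moreover, Theorem~\ref{thm:main} is an asymptotic result, since the error term $2ge^{-r/3}$ becomes small only for very large $N$. The scheme of Section~\ref{sec:small} has no such term.

\paragraph{Stronger guarantees.}
Our bounds are amortized, and the server is assumed to follow the protocol. The analysis of the loss also uses that the requests are independent of the client's coins. We have not addressed worst-case overhead, malicious servers, or requests chosen in response to the server's view.

\begin{thebibliography}{99}
\small

\bibitem{AFN17}
I.~Abraham, C.~W. Fletcher, K.~Nayak, B.~Pinkas, and L.~Ren.
Asymptotically tight bounds for composing ORAM with PIR.
In \emph{PKC}, 2017.

\bibitem{AKST14}
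D.~Apon, J.~Katz, E.~Shi, and A.~Thiruvengadam.
Verifiable oblivious storage.
In \emph{PKC}, 2014.

\bibitem{OptORAMa}
G.~Asharov, I.~Komargodski, W.-K. Lin, K.~Nayak, E.~Peserico, and E.~Shi.
OptORAMa: Optimal oblivious RAM.
In \emph{EUROCRYPT}, 2020.

\bibitem{BM26}
N.~Bitansky and N.~Mazor.
Secret-key PIR from one-way functions.
ECCC Report TR26-067, 2026.

\bibitem{CKRT04}
B.~Chazelle, J.~Kilian, R.~Rubinfeld, and A.~Tal.
The Bloomier filter: An efficient data structure for static support lookup tables.
In \emph{SODA}, 2004.

\bibitem{CIMR26}
C.~Chen, Y.~Ishai, T.~Mour, and A.~Rosen.
Secret-key PIR from random linear codes.
In \emph{STOC}, 2026.

\bibitem{CGKS98}
B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan.
Private information retrieval.
\emph{Journal of the ACM}, 45(6), 1998.

\bibitem{Burst}
J.~Dautrich, E.~Stefanov, and E.~Shi.
Burst ORAM: Minimizing ORAM response times for bursty access patterns.
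In \emph{USENIX Security}, 2014.

\bibitem{Onion}
S.~Devadas, M.~van Dijk, C.~W. Fletcher, L.~Ren, E.~Shi, and D.~Wichs.
Onion ORAM: A constant bandwidth blowup oblivious RAM.
In \emph{TCC}, 2016.

\bibitem{DP08}
M.~Dietzfelbinger and R.~Pagh.
Succinct data structures for retrieval and approximate membership.
In \emph{ICALP}, 2008.

\bibitem{Bucket}
C.~W. Fletcher, M.~Naveed, L.~Ren, E.~Shi, and E.~Stefanov.
Bucket ORAM: Single online roundtrip, constant bandwidth oblivious RAM.
Cryptology ePrint Archive, 2015.

\bibitem{GPR21}
G.~Garimella, B.~Pinkas, M.~Rosulek, N.~Trieu, and A.~Yanai.
Oblivious key-value stores and amplification for private set intersection.
In \emph{CRYPTO}, 2021.

\bibitem{GGH13}
C.~Gentry, K.~A. Goldman, S.~Halevi, C.~Jutla, M.~Raykova, and D.~Wichs.
Optimizing ORAM and using it efficiently for secure computation.
In \emph{PETS}, 2013.

\bibitem{GGM86}
O.~Goldreich, S.~Goldwasser, and S.~Micali.
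How to construct random functions.
\emph{Journal of the ACM}, 33(4), 1986.

\bibitem{GO96}
O.~Goldreich and R.~Ostrovsky.
Software protection and simulation on oblivious RAMs.
\emph{Journal of the ACM}, 43(3), 1996.

\bibitem{HILL99}
J.~H{\aa}stad, R.~Impagliazzo, L.~A. Levin, and M.~Luby.
A pseudorandom generator from any one-way function.
\emph{SIAM Journal on Computing}, 28(4), 1999.

\bibitem{IKOS04}
Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, and A.~Sahai.
Batch codes and their applications.
In \emph{STOC}, 2004.

\bibitem{KM19}
E.~Kushilevitz and T.~Mour.
Sub-logarithmic distributed oblivious RAM with small block size.
In \emph{PKC}, 2019. arXiv:1802.05145.

\bibitem{LN18}
K.~G. Larsen and J.~B. Nielsen.
Yes, there is an oblivious RAM lower bound!
In \emph{CRYPTO}, 2018.

\bibitem{MN14}
M.~A. Maddah-Ali and U.~Niesen.
Fundamental limits of caching.
\emph{IEEE Transactions on Information Theory}, 60(5), 2014.

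\bibitem{Ring}
L.~Ren, C.~W. Fletcher, A.~Kwon, E.~Stefanov, E.~Shi, M.~van Dijk, and S.~Devadas.
Constants count: Practical improvements to oblivious RAM.
In \emph{USENIX Security}, 2015.

\bibitem{SCSL11}
E.~Shi, T.-H.~H. Chan, E.~Stefanov, and M.~Li.
Oblivious RAM with $O((\log N)^3)$ worst-case cost.
In \emph{ASIACRYPT}, 2011.

\bibitem{SSS12}
E.~Stefanov, E.~Shi, and D.~Song.
Towards practical oblivious RAM.
In \emph{NDSS}, 2012.

\bibitem{PathORAM}
E.~Stefanov, M.~van Dijk, E.~Shi, T.-H.~H. Chan, C.~W. Fletcher, L.~Ren, X.~Yu, and S.~Devadas.
Path ORAM: An extremely simple oblivious RAM protocol.
\emph{Journal of the ACM}, 65(4), 2018.

\bibitem{SJ17}
H.~Sun and S.~A. Jafar.
The capacity of private information retrieval.
\emph{IEEE Transactions on Information Theory}, 63(7), 2017.

\end{thebibliography}

\end{document}
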